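# A bound of degree 32/3 for the Directed Grid Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(k)$ be the least directed treewidth that forces a cylindrical grid of order $k$ as a butterfly minor. Kawarabayashi and Kreutzer proved that $f(k)$ is finite. Campos, Ibiapina, Lopes, Nogueira, and Sau recently bounded it by a polynomial of degree $20\,031\,568$, and Luo, Pan, and Zhao then obtained $O(k^{92}\log^{15}k)$. We prove that $f(k)=O(k^{32/3}\operatorname{polylog}k)$, and so $f(k)=O(k^{11})$. The proof has two stages. The first one finds the grid or a cycle of well-linked sets of any prescribed width $w$ and length $\ell$, and needs directed treewidth only $(k^2+w)w\ell^2$, up to logarithmic factors. The second one finds the grid in such a cycle of width $O(k^2)$ and length $O(k^{10/3}\log^2k)$.

**Keywords:** directed treewidth, cylindrical grid, Directed Grid Theorem, cycle of well-linked sets, Eulerian digraph, cut-matching game.

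## 1 Introduction

By the Grid Theorem of Robertson and Seymour [19], large treewidth forces a large grid minor. Chekuri and Chuzhoy [5] showed that a polynomial bound suffices. For the $k\times k$ grid, Chuzhoy and Tan [7] lowered this bound to $O(k^9\operatorname{polylog}k)$, and Hajiaghayi [8] has announced $O(k^6\operatorname{polylog}k)$.

The directed analogue concerns the directed treewidth $\operatorname{dtw}$ of Johnson, Robertson, Seymour, and Thomas [10] and Reed [17]. The *cylindrical grid* $G_k$ consists of $k$ disjoint cycles and $2k$ disjoint paths. Each path meets each cycle once, the paths occur in the same cyclic order on all cycles, and they cross the cycles alternately in the orders $1,\dots,k$ and $k,\dots,1$. A *butterfly minor* is obtained from a subgraph by repeatedly contracting an arc that is the only one leaving its tail or the only one entering its head.

Kawarabayashi and Kreutzer [11] proved that directed treewidth $f(k)$ forces $G_k$ as a butterfly minor, for some function $f$. Hatzel, Kreutzer, Garlet Milani, and Muzi [9] made $f$ elementary. The first polynomial bound, $O(k^{20\,031\,568})$, is due to Campos, Ibiapina, Lopes, Nogueira, and Sau [3]. The best bound that we know of is $O(k^{92}\log^{15}k)$, by Luo, Pan, and Zhao [16].

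**Our contribution.** We bring the degree below $11$.

**Theorem 1.1.** *There is a constant $c$ such that, for every $k\ge2$, every digraph of directed treewidth at least $c\,k^{32/3}\log^c k$ contains $G_k$ as a butterfly minor.*

We do not determine the optimal degree. The best known lower bound is $\Omega(k^2\log k)$; see [3].

### 1.1 Cycles of well-linked sets, and the two stages

A *linkage* is a set of vertex-disjoint paths. Following [9], a *path of well-linked sets* of width $w$ and length $\ell$ has disjoint subgraphs $S_1,\dots,S_\ell$, its *clusters*. (Our length counts the clusters.) Each cluster has disjoint sets of $w$ *inputs* and $w$ *outputs*, and it contains a linkage from any set of inputs onto any equally large set of outputs. Disjoint *joining paths*, which meet the clusters only at their ends, lead from the outputs of each $S_i$, $i<\ell$, onto the inputs of $S_{i+1}$. A *cycle of well-linked sets* also has such paths from $S_\ell$ to $S_1$.

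We call a digraph *subcubic* if every vertex has positive in-degree, positive out-degree, and total degree at most three.

**Theorem 1.2 (Stage 1).** *There is a constant $c$ such that the following holds for all $t,w,\ell\ge2$. Every digraph of directed treewidth at least $c\,(t+w)w\ell^2\log^c(tw\ell)$ contains a cycle of well-linked sets of width $w$ and length $\ell$, or a subdivision of every subcubic digraph with at most $t$ vertices.*

**Theorem 1.3 (Stage 2).** *There is a constant $c$ such that, for all large $k$, every cycle of well-linked sets of width $100k^2$ and length at least $c\,k^{10/3}\log^2k$ contains $G_k$ as a butterfly minor.*

Theorem 1.2 replaces the first two of the three stages of [3, 9, 16]. The counterpart of Theorem 1.3 in [16] needs width $O(k^2)$ and length $O(k^4)$.

### 1.2 What the proof uses

We use standard facts on flows, matroids, and entropy, linear-programming duality, the Local Lemma, and the Erdős–Szekeres Theorem. The only other results that we quote are Propositions 3.1–3.3. We borrow several ideas, and prove what we need in each case.

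- From [3], we take clocks obtained by duality, windows in two orientations, and the growth of sets of realized bijections, which builds on an argument of Babai [1]. The use of levels to find long chains also comes from [3].
- Recursively subdivided windows, levels that remember an incoming set, and randomly reserved paths appear in [16]. So does Lemma 3.7, in essence; for undirected graphs, see Korhonen and Lokshtanov [13].
- The reduction to Eulerian digraphs of small degree is due to Chekuri, Ene, and Pilipczuk [6].
- Our optimal partition into small sets follows Chekuri and Chuzhoy [5]. They also played the cut-matching game with one round in each cluster [4].
- The random partition in Lemma 5.3 is in the style of Călinescu, Karloff, and Rabani [2].
- Lemma 8.2 resembles pebble motion on graphs [14]. Monotone returns go back to Reed, Robertson, Seymour, and Thomas [18].

**Organization.** Section 2 outlines the proof, and Section 3 collects the tools. Section 4 proves a density theorem. Sections 5–7 carry out Stage 1, Section 8 carries out Stage 2, and Section 9 combines them.

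## 2 An overview of the proof

**Step 1: many meetings give a path of well-linked sets.** Consider two linkages whose meetings are ordered by a clock. We show that an average of about $w\ell^2$ meetings per path suffices. Unlike the thresholds in [3, 16], ours depends only polylogarithmically on the number of paths.

**Step 2: the way back.** We divide an Eulerian digraph into regions, such that a path of well-linked sets that crosses a region can always be closed into a cycle. By Step 1, we may then assume that any few flows through a region can be rerouted with few meetings.

**Step 3: few meetings give a subdivision.** Rerouting changes the pairing of the ends of a flow. We therefore fix the regions one after another, playing the cut-matching game as we go. We obtain a random walk between independent ends, two copies of which rarely meet.

**Step 4: extracting the grid.** Every seven consecutive clusters can either move tokens while preserving their order, or help to permute them. In the first case, $O(k^2)$ such blocks give the grid. In the second case, $O(k^2\log^2k)$ blocks realize any permutation of $k$ tokens. We then alternate permutations with paths that cross $k^{2/3}$ tokens.

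## 3 Preliminaries

Paths are directed unless we say otherwise, and disjoint means vertex-disjoint. We write $\log$ for the logarithm to base $2$. Auxiliary digraphs may have parallel arcs. A digraph is *Eulerian* if every vertex has equal in-degree and out-degree. Then every vertex set is entered and left by equally many arcs.

A vertex set is *linked* if there is a linkage from $A$ onto $B$ for all its disjoint subsets $A,B$ of equal size. A path of well-linked sets $H$ is *entered along* a linkage $\mathcal F$ if two conditions hold:

- the inputs of its first cluster lie on distinct paths of $\mathcal F$, which avoid $H$ before these inputs;
- the outputs of its last cluster lie on distinct paths of $\mathcal F$, which avoid $H$ after these outputs.

**Proposition 3.1** ([17] and [10, (2.2)]). *Every digraph $D$ has a linked set of size $\Omega(\operatorname{dtw}(D))$. If $D$ is Eulerian with out-degrees at most $\Delta$, then its underlying graph has treewidth less than $(2\Delta+1)(\operatorname{dtw}(D)+1)$.*

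In each round of the *cut-matching game* on an even number $n$ of points, the cut player chooses a bisection, and the opponent chooses a perfect matching across it.

**Proposition 3.2** (Khandekar, Rao, and Vazirani [12]). *The cut player can ensure that, after $O(\log^2n)$ rounds, every set $S$ of at most $n/2$ points is joined to its complement by at least $|S|/2$ matching edges, counted with multiplicity.*

**Proposition 3.3** (Leighton and Rao [15], directed product flows). *Let $T$ be a set of $n\ge2$ vertices of a digraph. Suppose that at least $\beta\min(|S\cap T|,|T\setminus S|)$ arcs leave every vertex set $S$. Then there is a random path whose ends are independent and uniform in $T$, and that uses each arc with probability $O(\log n/(\beta n))$.*

**Lemma 3.4.** *Place an even number $n$ of terminals at vertices of a digraph. Suppose that, for every bisection $(A,B)$, there are paths matching $A$ to $B$ with each vertex on at most $a$ of them. Then there are $O(n\log^2n)$ paths between terminals, with each vertex on $O(a\log^2n)$ of them, that have the following property. As arcs on the terminals, they form an Eulerian digraph in which at least $\min(|S|,n-|S|)$ arcs leave every set $S$.*

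*Proof.* Play the game with the matchings given by the paths from $A$ to $B$. In each round, keep four copies of these paths and four copies of paths matching $B$ to $A$. ∎

**Lemma 3.5.** *An integral acyclic flow, with any sources and sinks, that carries at most $a$ units through each vertex is the sum of $a$ linkages.*

*Proof.* Form a bipartite multigraph with two copies $v^-,v^+$ of each vertex. Add an edge $u^+v^-$ for each unit on an arc $uv$. Add a pendant edge at $v^-$ for each unit supplied at $v$, and at $v^+$ for each unit absorbed there. Finally, add edges $v^-v^+$ until both copies have degree $a$. By König's Theorem, this multigraph has a proper edge colouring with $a$ colours. Each colour gives a linkage. ∎

**Lemma 3.6.** *Let $H$ be a path of well-linked sets of width at least $w$ and length $\ell$. Suppose that, for every set $Y$ of fewer than $w$ vertices, some walk from a last output to a first input avoids $Y$ and has no inner vertex in $H$. Then there is a cycle of well-linked sets of width $w$ and length $\ell$.*

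*Proof.* Menger's Theorem, applied in the union of these walks, gives $w$ disjoint return paths. Keep $w$ joining paths between each two consecutive clusters. ∎

**Lemma 3.7.** *Suppose that $D$ has a random walk whose ends are independent uniform members of a finite family of vertices, and that two independent copies meet with probability at most $1/(1000t)$. Then $D$ contains a subdivision of every subcubic digraph $H$ with at most $t$ vertices.*

*Proof.* Subdivide every arc of $H$ twice. Map the resulting vertices independently and uniformly to the family. Given this map, choose independently for each arc a walk conditioned on its ends. For two arcs without a common end, consider the event that their walks meet. It has probability at most $1/(1000t)$ and is mutually independent of all but $54t$ such events. By the Local Lemma, we can avoid all these events.

For $v\in V(H)$, let $B_v$ be the union of the walks of the arcs at $v$. These unions are disjoint, and so are the walks of the middle arcs. Shorten the middle walk of each arc $uv$ to a path that meets $B_u\cup B_v$ only at its ends. This path starts on a walk leaving $u$, ends on a walk entering $v$, and misses every other $B_x$. Inside $B_v$, every arrival point therefore reaches every departure point. There are at most three such points, so an in-tree or an out-tree in $B_v$ completes the subdivision. ∎

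## 4 The density theorem

A *clock* for two linkages $\mathcal F,\mathcal Q$ is a pair of real functions $\Phi,\varphi$ on their vertices. We require that $(\Phi,\varphi)$ strictly increases lexicographically along the paths of $\mathcal F$, and that $(-\Phi,\varphi)$ does so along the paths of $\mathcal Q$. Having a clock is symmetric in the two linkages. By a small perturbation, we may assume that $\varphi$ is injective.

**Theorem 4.1.** *There is a constant $c_0$ with the following property. Let $\mathcal F,\mathcal Q$ have a clock. Let $\mathcal A,\mathcal B$ be non-empty linkages of subpaths of paths of $\mathcal F,\mathcal Q$, respectively, and let $n=|\mathcal A|+|\mathcal B|$. Suppose that at least $nw\ell^2\log^{c_0}(2n)$ pairs in $\mathcal A\times\mathcal B$ meet. Then the union of $\mathcal A$ and $\mathcal B$ contains a path of well-linked sets of width $w$ and length $\ell$, entered along $\mathcal F$ or $\mathcal Q$.*

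The proof occupies this section and takes place in the union of $\mathcal A$ and $\mathcal B$. Let $\lambda=\log(2n)$, let $C$ be a large constant, and put
$$J=\lceil C\lambda\rceil,\qquad W=10w,\qquad u=10^6WJ^4,\qquad M=24\ell J^3(J+2),$$
$$b=\lceil C\lambda^2\rceil uJ^2M,\qquad d=bJ^3M.$$
Choose $c_0$ such that $d\le w\ell^2\lambda^{c_0}$.

### 4.1 Windows, gaps, and gates

Repeatedly delete a path that meets fewer than $d$ paths of the other family. Some number $T>0$ of meeting pairs remains, on at most $2T/d$ paths. For each such pair choose one common vertex, its *crossing*.

Split the set of crossings recursively. If a set has several values of $\Phi$, separate the lower half of these values from the upper half. Otherwise, halve the set according to $\varphi$. Singletons are left unchanged. This gives a binary tree of depth $O(\lambda)$ that ends in singletons.

The *window* of a node with several values of $\Phi$ consists of all vertices whose value lies in their range. The window of any other node consists of the vertices with its value of $\Phi$ and with $\varphi$ in its range. The windows at one depth are disjoint, and they are intervals in both lexicographic orders.

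For each crossing, take the deepest node containing it in which both of its paths have at least $b$ crossings. In the child containing it, one of the two paths has fewer than $b$. We *select* $T'=\Omega(T/\lambda)$ crossings for which the depth is the same and this path belongs to the same family, say $\mathcal A$. From now on, we use only the windows at this depth, in the order $(\Phi,\varphi)$.

A *site* is the intersection of a path of $\mathcal A$ with a window, provided that it contains a selected crossing. A *crosser* is defined likewise for $\mathcal B$. Each site or crosser contains at least $b$ crossings, so there are at most $T/b$ of each. A site contains at most $2b$ selected crossings.

Let $b'=\lceil T'b/(2T)\rceil$, so that $b'=\Omega(b/\lambda)$ and $b'\ge u$. The sites with fewer than $b'$ selected crossings contain at most $T'/2$ of them in total. Discard these sites, and retain exactly $b'$ selected crossings in each other site. At least $T'/(4b)$ sites remain.

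A *gap* is the subpath of a path of $\mathcal A$ from the last vertex of a site to the first vertex of its next site. The *closure* $\bar x$ of a gap $x$ includes these two sites. Let $g\le n^2$ be the number of gaps.

Divide the retained crossings along each crosser into consecutive groups of $u$, ignoring a remainder. A *gate* is the subpath that spans two consecutive groups. Every vertex lies in at most two closures and at most two gates.

A gate gives a *step* from a gap $x$ to a gap $y$ if $x$ ends at a site that meets its first group and $y$ begins at a site that meets its second group. Give each step weight $1/(b'u)$. A *trajectory* is a sequence of consecutive steps, weighted by the product of their weights. It defines a walk from the first vertex of its first gap to the last vertex of its last gap, inside its closures and gates.

The steps leaving a gap have total weight at most $1$, and so do those entering it. Weight is missing only at the ends of crossers, at most $2u/b'$ for each, and at the ends of paths of $\mathcal A$, at most $2$ for each. The average missing weight per gap is therefore
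$$\eta=O(\lambda^2u/b+\lambda b/d)\le 1/(48J^2M).$$
Add *dummy* steps to obtain a doubly stochastic Markov chain on the gaps, started from the uniform distribution. Each of its steps is a dummy with probability $\eta$.

**Observation 4.2.** *Let $B$ be a set of gaps that all begin, or all end, in one window. The trajectories from $B$ to a fixed gap have total weight at most $1$, and so do those from a fixed gap to $B$. The trajectories with at least one step between two fixed gaps have total weight at most $1/u$.*

*Proof.* Before its first dummy step, the chain, run forward or backward, visits $B$ at most once. For the last assertion, apply this to the gaps reached through each of the at most $b'$ possible first gates. ∎

### 4.2 Bridges

A *bridge* consists of two sets $A,B$ of between $0.99u$ and $u$ gaps, a family of *own* trajectories from $A$ to $B$, and a number $f>0$. The own trajectories have between $1$ and $J$ steps. The gaps of $A$ begin in one window, the *first window* of the bridge. The gaps of $B$ end in a later one, its *last window*.

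We call $x\in A$ and $y\in B$ *partners* if the own trajectories from $x$ to $y$ weigh at least $f/2$. We require the following.

- **(B1)** The own trajectories between any two gaps weigh at most $f$.
- **(B2)** Every gap of $A\cup B$ has at most $0.01u$ non-partners on the other side.
- **(B3)** If $x,y$ are partners, then any $W$ vertices outside $\bar x\cup\bar y$ are avoided by the walk of some trajectory from $x$ to $y$.

**Lemma 4.3.** *Let $\mathcal C$ be a family of trajectories that is closed under taking subtrajectories. If its members with $J$ steps have total weight at least $1$, then there is a bridge whose own trajectories belong to $\mathcal C$.*

*Proof.* For $j\ge1$, let $p_j$ be the largest total weight of the $j$-step members of $\mathcal C$ between two fixed gaps. Put $p_0=1/u$. Let $\gamma$ be largest such that
$$p_i\le 3e^{-\gamma i}/u\qquad(0\le i\le J),$$
and let equality hold at $j\ge1$. Since $p_J\ge g^{-2}$, we have $\gamma\le10^{-5}$. Since $p_j\le1/u$, we have $\gamma>0$ and $j\ge3$.

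Put $f=3e^{-\gamma(j-2)}/u$. Then $p_{j-2}\le f$ and $p_j\ge(1-2\gamma)f$. Take two gaps that attain $p_j$, and average over the first and the last gate. We find $u$ gaps after some first gate and $u$ gaps before some last gate such that the $(j-2)$-step members of $\mathcal C$ between a pair of them weigh at least $(1-2\gamma)f$ on average. Here a gap that does not exist contributes zero.

At most $10^{-4}u^2$ of these pairs have weight below $f/2$. Delete the gaps that lie in more than $0.01u$ such pairs, and let $A,B$ be the remaining sets. Let the own trajectories be the $(j-2)$-step members of $\mathcal C$ from $A$ to $B$. Then (B1) and (B2) hold.

Let $x,y$ be partners, and let $v\notin\bar x\cup\bar y$. The own trajectories from $x$ to $y$ that are at a given inner gap after $i$ steps weigh at most $p_ip_{j-2-i}$. Those that use a given gate in step $i$ weigh at most
$$(up_{i-1})(up_{j-2-i})/(b'u)\le p_{i-1}p_{j-2-i}.$$
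Hence those whose walk contains $v$ weigh at most $15Jf/u<f/(2W)$. This proves (B3). ∎

Start with the family of all trajectories, and apply Lemma 4.3 repeatedly. After each application, remove all trajectories that contain an own trajectory of the new bridge. Different bridges then have different own trajectories. At the end, the removed $J$-step trajectories weigh at least $g(1-J\eta)-1\ge g/2$. Thus
$$\text{the own trajectories of all bridges have total weight at least }g/(2J).\tag{1}$$

### 4.3 Counting levels

We treat the bridges in the order of their first windows. Each bridge receives a *level*, a set $X\subseteq A$ of size $W$, and the set
$$B^*=\{y\in B: y\text{ has at least }0.9W\text{ partners in }X\}.$$
By (B2), we have $|B^*|\ge0.89u$.

A bridge $K$ *feeds* a bridge $K'$ if its last window precedes the first window of $K'$, and there are $W$ disjoint paths from last vertices of gaps in $B^*(K)$ to first vertices of gaps in $A(K')$. These paths must lie in or between the two windows.

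If no bridge feeds $K'$, then $K'$ has level $1$ and $X(K')$ is arbitrary. Otherwise, choose a feeding bridge of largest level. Give $K'$ the next level, and let $X(K')$ consist of the gaps at which the $W$ paths arrive.

**Lemma 4.4.** *Some bridge has level at least $2\ell$.*

*Proof.* Suppose not. Call an own trajectory *marked* if it ends in $B^*$, and give it the level of its bridge. By (B1) and (B2), the marked trajectories carry at least a third of the own weight of each bridge.

At most $J$ marked trajectories start at any given time of the chain. By (1), at least one does so with probability at least $1/(6J^2)$. With probability at least $1/(12J^2)$, this happens at $M/(12J^2)$ or more of the first $M$ times. A dummy occurs in the first $M+J$ steps with probability at most $1/(24J^2)$.

Call subtrajectories *separated* if at least two steps lie between any two of them. By the choice of $M$, there is a level $i$ such that the trajectories containing $J$ separated marked trajectories of level $i$ weigh at least $g/(48\ell J^2)$. From now on, we consider only marked trajectories of level $i$.

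For $r\ge1$, let $a_r$ be the largest total weight of the trajectories between two fixed gaps that contain $r$ separated marked trajectories. Put $a_0=3/u$. Then $a_r\le3/u$ for all $r$, and
$$a_J\ge1/(48\ell J^2g).\tag{2}$$
We claim that, for $r\ge3$,
$$a_r\le4WJ^4\sum_{r_1+r_2=r-3}a_{r_1}a_{r_2}.\tag{3}$$

Decompose a trajectory counted by $a_r$ at a marked subtrajectory that ends earliest and at one that starts latest. Let $K$ and $K'$ be their bridges. The middle part contains $r-2$ separated marked trajectories.

The initial parts, up to and including the first marked trajectory, weigh at most $J^2$ in total. Indeed, in any run of the chain, at most $J^2$ marked trajectories start before one has been completed. Fix $K$ and the gap at which this marked trajectory starts, and allow all marked trajectories of $K$ from that gap. After normalization, their last gap has a distribution $\nu$ on $B^*(K)$ with values at most $3/u$, by (B1) and (B2). Symmetrically, the final parts contribute a factor $J^2$ and a distribution $\nu'\le3/u$ on $A(K')$.

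It remains to bound the weight of the middle parts, averaged over $\nu\times\nu'$. Since $K$ and $K'$ have the same level, $K$ does not feed $K'$. By Menger's Theorem, some set of fewer than $W$ vertices meets the walks of all middle parts.

Split a middle part at a closure or a gate that contains one of these vertices. There are at most $4W$ choices, and the split destroys at most one of the separated marked trajectories. If $r_1$ and $r_2$ of them lie on the two sides, then a fixed closure contributes at most $a_{r_1}a_{r_2}$. For $r_1=0$ or $r_2=0$, we use here Observation 4.2 and the bounds on $\nu,\nu'$. A fixed gate contributes at most $u^2a_{r_1}a_{r_2}/(b'u)\le a_{r_1}a_{r_2}$. This proves (3).

For $r\ge3$, we have $\sum_{r_1+r_2=r-3}(r_1+1)^{-2}(r_2+1)^{-2}\le56(r+1)^{-2}$. Induction with (3) now gives
$$a_r\le\frac{108}{u\,2^r(r+1)^2}.$$
Since $\ell\le n$ and $g\le n^2$, this contradicts (2). ∎

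### 4.4 Building the clusters

*Proof of Theorem 4.1.* By Lemma 4.4, there are bridges $K_1,\dots,K_{2\ell}$ and linkages $\mathcal L_i$ of $W$ paths from a set $Y_i\subseteq B^*(K_i)$ to $X(K_{i+1})$. We build one cluster for each odd $i$.

At least half of the gaps of $X(K_i)$ have at least $0.8W$ partners in $Y_i$. Take the first vertices of $w$ such gaps as the inputs. The paths of $\mathcal L_{i+1}$ that end at the next inputs are the joining paths, and their starts are the outputs. For the last cluster, take as outputs the last vertices of any $w$ gaps of $B^*(K_{2\ell})$. The cluster is induced by its inputs, its outputs, and all vertices strictly between the first window of $K_i$ and the last window of $K_{i+1}$.

Consider $s\le w$ inputs, $s$ outputs, and a set $Z$ of fewer than $s$ vertices. Among the corresponding gaps, an input gap $x$ and an output gap $y$ have closures that miss $Z$. At least $0.7W$ paths of $\mathcal L_i$ join a partner of $x$ to a partner of $y$. For all but $3|Z|<0.3W$ of them, $Z$ misses the path and the closures of its two gaps. Applying (B3) twice, we find a walk from $x$ to $y$ in the cluster that avoids $Z$. Menger's Theorem gives the required linkages.

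The clusters and the joining paths are disjoint as required, because they occupy successive intervals of the order. The gaps of the first inputs all leave one window, so they lie on distinct paths of $\mathcal F$. Our construction has no other vertex in or before this window. The symmetric statement holds for the last outputs, so the construction is entered along $\mathcal F$. ∎

## 5 An Eulerian core

In Sections 5–7 we prove Theorem 1.2. Let $\lambda=\log(tw\ell)$. Choose a large constant $C_1$, and then a much larger constant $C_2$. Let $N$ be the least even integer above $(t+w)w\ell^2\lambda^{C_2}$, and let $M=N\lambda^{C_1}$. We may assume that $t$ exceeds any fixed constant, so that $\log N\le3\lambda$ and $2M\le N^2$. The notation $\tilde O,\tilde\Omega$ hides constants and powers of $\lambda$ that **do not depend on $C_1$ or $C_2$**.

We assume throughout that the digraph $D$ has no cycle of well-linked sets of width $w$ and length $\ell$.

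Pass to a minimal subgraph of directed treewidth at least a large constant times $N$. Deleting a vertex lowers directed treewidth by at most one, so all its subgraphs have directed treewidth $O(N)$. By Proposition 3.1, it has a linked set $T$ of size $N$. Let $G$ be the union, with multiplicities, of the paths that Lemma 3.4 gives for $T$, and let $V=V(G)$. Then $G$ is connected and Eulerian, and its out-degrees are at most some $\Delta=\tilde O(1)$. By Proposition 3.1, its underlying graph has treewidth $\tilde O(N)$.

A *port* of $S\subseteq V$ is an arc with exactly one end in $S$, and $\partial(S)$ is the number of ports. We have
$$\partial(S)\ge\min(|S\cap T|,|T\setminus S|).$$
We call $S$ *$\beta$-cohesive* if the following holds for every partition of $S$ into two sides. If the sides are incident with $n_1\le n_2$ ports of $S$, then at least $\beta n_1$ arcs join them.

Let $h=\tilde O(1)$, $h\ge2$, bound the number of rounds in Proposition 3.2 on at most $N$ points. Put $\rho=N/(100h)$. A set $S$ is *small* if $\partial(S)\le\rho$ and $|S\cap T|\le\rho$. If $\partial(S)\le\rho$, then $S$ or its complement is small.

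Let $\alpha=\varepsilon/(h\lambda)$ for a small constant $\varepsilon>0$, and let $\psi(x)=x^{1+\alpha}$. For $1\le x\le N^2$, we have $x\le\psi(x)\le(1+O(\varepsilon/h))x$ and $\psi'(x)\le2$. Define $\mu(S)$ as the least value of $\sum_P\psi(\partial(P))$ over all families of small sets $P$ that cover $S$. The function $\mu$ is monotone and subadditive, and
$$\mu(S)\le\psi(\min(\partial(S),\rho))\quad\text{if $S$ is contained in a small set.}\tag{4}$$

**Lemma 5.1.** *There is a set $Z\subseteq V$, partitioned into small sets called* parts, *with the following properties, where $n=\partial(Z)$.*

1. *Each part $P$ is $(\alpha/6)$-cohesive, and every small set $P'\supseteq P$ has $\partial(P')\ge\partial(P)$. For every union $S$ of parts, $\mu(S)=\sum_{P\subseteq S}\psi(\partial(P))$.*
2. *The sum $m=\sum_P\partial(P)$ satisfies $\max(N,2n)\le m\le2M$.*
3. *If $Z\ne V$, then $\rho<n=\tilde O(N)$, no small set contains $V\setminus Z$, and $Z$ is $(1/5)$-cohesive. Moreover, if $S\subseteq Z$ and $\partial(Z\setminus S)\le n-s$ with $s\ge0$, then $\mu(S)=\tilde\Omega(sM/N)$.*

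*Proof.* If $\mu(V)\le2M$, take $Z=V$. Otherwise, let $\chi(x)=x(x+\rho)$. Choose a non-empty set $Z$ with $\mu(Z)\le M$ that maximizes $r=\mu(Z)/\chi(\partial(Z))$.

Take an optimal cover of $Z$ whose sets have the least total size. These sets are disjoint, since
$$\partial(P\setminus P')+\partial(P'\setminus P)\le\partial(P)+\partial(P').$$
Optimality gives $\partial(Z\cap P)\ge\partial(P)$, and so $\partial(Z\cup P)\le\partial(Z)$ by submodularity. We may therefore add the sets of the cover to $Z$, one at a time, and take them as the parts.

Split a part into sides with $n_1\le n_2$ ports and $e$ arcs between them. If $e\le n_1$, then both sides are small. By optimality,
$$4e\ge\psi(n_1+n_2)-\psi(n_1)-\psi(n_2)\ge\alpha n_1\ln2.\tag{5}$$
Hence the parts are $(\alpha/6)$-cohesive. The rest of item 1 is immediate from optimality. If $Z=V$, then item 2 follows from $\partial(P)\ge|P\cap T|$.

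Suppose that $Z\ne V$. Take a nice tree decomposition of width $\tilde O(N)$ with an empty root bag. For each node, consider the set of vertices that occur below it but not in its bag. Each such set has $\tilde O(N)$ ports. Take a lowest node whose set has $\mu>M$. By subadditivity, the set of one of its children has $M/2\le\mu\le M$. Hence $r=\tilde\Omega(M/N^2)$. Consequently $n\le\sqrt{M/r}=\tilde O(N)$, and $r\rho\ge200h$ by the choice of $C_1$.

No small set contains $V\setminus Z$, because $\mu(V)>2M$. If $n\le\rho$, then $Z$ is small and $r\le2/\rho$, a contradiction. So $n>\rho$, and $m\ge\mu(Z)/2\ge r\rho n/2$ gives item 2.

Split $Z$ into sides with $n_1\le n_2$ ports and $e\le n_1$ arcs between them. Maximality and subadditivity give $\chi(n)\le\chi(n_1+e)+\chi(n_2+e)$. Thus
$$n_1n\le2n_1n_2\le2e(n+e+\rho)\le5en.$$
Finally, a set $S$ as in item 3 satisfies $\mu(S)\ge\mu(Z)-\mu(Z\setminus S)\ge r(\chi(n)-\chi(n-s))\ge rns$. ∎

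Let $G^\circ$ be the undirected multigraph obtained from $G[Z]$ by identifying each part to one vertex.

**Lemma 5.2.** *There are $h$ disjoint unions of parts, called* hubs, *that are $(\alpha/6)$-cohesive with respect to partitions into unions of parts. Every cut of $G^\circ$ that separates two hubs has more than $\rho/6$ edges.*

*Proof.* For a union $S$ of parts, put $\operatorname{vol}(S)=\sum_{P\subseteq S}\partial(P)$. Divide the parts into at most $100h$ groups of volume at most $m/(40h)$. At least $(m-n)/2\ge m/4$ arcs join different parts, and any $2h$ groups are incident with at most $m/20$ of them. We can thus choose greedily $h$ disjoint sets $S$, each made of at most two groups and containing $\Omega(m/h^2)$ of these arcs.

Each such set has $\partial(S)\le(1-\Omega(1/h))\operatorname{vol}(S)$. Hence $\psi(\partial(S))<\mu(S)$ if $\varepsilon$ is small. Partition $S$ into unions of parts so as to minimize the sum of $\psi(\partial(\cdot))$. By (4), some class is contained in no small set, and we take it as a hub. It is cohesive by the computation in (5).

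If a cut of $G^\circ$ has at most $\rho/6$ edges, then one of its sides has at most $\rho$ ports, by Lemma 5.1(3). This side or its complement in $V$ is small, so the cut does not separate two hubs. ∎

The next lemma shows that almost all ports entering $Z$ reach many ports leaving it. Reachability between ports refers to their ends in $Z$.

**Lemma 5.3.** *Suppose that $Z\ne V$. We can declare $\tilde O(N^2/M)$ ports of $Z$* bad, *and the others* good, *such that the following holds. There is a family $\mathcal O$ of $n^{O(\Delta w)}$ sets, each consisting of at least $\rho/4$ leaving ports. For every set $X$ of $4\Delta w$ good entering ports and every set $Y$ of fewer than $w$ vertices, all ports of some member of $\mathcal O$ are reachable from $X$ in $G[Z]-Y$. The same holds with all directions reversed, for a family $\mathcal I$.*

*Proof.* Call a set $X$ of $4\Delta w$ entering ports *trapped* if it reaches fewer than $\rho/4$ leaving ports in $G[Z]-Y$, for some $Y$ with $|Y|<w$. Take a maximal family $X_1,\dots,X_s$ of disjoint trapped sets, with witnesses $Y_i$, and declare their ports bad.

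Let $S_i$ be the set of vertices reachable from $X_i$ in $G[Z]-Y_i$. At most $\rho/4+\Delta w$ arcs leave $S_i$, so $\partial(S_i)\le\rho$. By Lemma 5.1(3), the set $S_i$ is small. The union $S$ of the sets $S_i$ contains the heads of at least $3s\Delta w$ entering ports, and it sends at most $s\Delta w$ arcs to $Z\setminus S$. Counting the arcs that enter $Z\setminus S$, we get $\partial(Z\setminus S)\le n-4s\Delta w$.

We now bound $\mu(S)$. Order the sets $S_i$ at random, and assign each vertex of $S$ to the first one that contains it. Let $H(v)=1+1/2+\dots+1/j$ if $v$ lies in exactly $j$ of the sets, with $H(v)=0$ if $j=0$.

If an arc $uv$ leaves no $S_i$, then it is a port of some class of the assignment with probability at most $H(v)-H(u)$. These differences sum to zero over all arcs, since $G$ is Eulerian. At most $n$ arcs leave some $S_i$. Hence, for some order, the classes have $O(n\lambda)$ ports in total. By (4), $\mu(S)=\tilde O(N)$, and Lemma 5.1(3) gives $4s\Delta w=\tilde O(N^2/M)$.

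Now fix a set $X$ of $4\Delta w$ good entering ports. The sets of leaving ports that can be reached from $X$ by disjoint paths in $G[Z]$ form a matroid, a gammoid. By Menger's Theorem, a set has rank less than $w$ exactly if fewer than $w$ vertices cut it off from $X$. Since $X$ is not trapped, every flat of rank less than $w$ omits at least $\rho/4$ ports.

Let $\mathcal O$ consist of the complements of these flats, over all $X$. A flat is determined by $X$ and a basis, which gives the bound on $|\mathcal O|$. For given $X$ and $Y$, the required member is the complement of the flat spanned by the unreachable ports. The reversed statement is symmetric. ∎

## 6 Routes with few meetings

The *regions* are the parts and, if it is non-empty, the set $U=V\setminus Z$. A *route* through a region $R$ consists of a port entering $R$, a path in $G[R]$, and a port leaving $R$, in succession. Two routes *meet* if these paths share a vertex. A route is *bad* if it passes through $U$ and has a bad port, and *good* otherwise.

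A *flow in $R$* assigns an integer to every arc with an end in $R$, and it is conserved at every vertex of $R$. A negative value means that the arc is traversed backward.

**Lemma 6.1.** *Let $f_1,\dots,f_q$ be non-negative flows in a part $P$, where $q$ and all values are $\tilde O(1)$. Then there are multisets $\mathcal R_1,\dots,\mathcal R_q$ of routes through $P$ such that $\mathcal R_j$ uses each port $e$ exactly $f_j(e)$ times, and $\tilde O(w\ell^2\partial(P))$ pairs of all these routes meet.*

*Proof.* Let $a=\tilde O(1)$ bound the total flow through a vertex. Consider all non-negative real flows with the same values on the ports and with total flow at most $a$ through each vertex. Among them, minimize the sum of all values. Duality gives numbers $\omega(v)\ge1$ and potentials $\varphi_j$ such that
$$\varphi_j(v)-\varphi_j(u)\le\omega(v)$$
for each arc $uv$ of $G[P]$, with equality on the support of the $j$-th optimal flow. This support is therefore acyclic. It carries an integral flow with the same port values and at most $a$ units through each vertex. By Lemma 3.5, this flow is the sum of $a$ linkages of routes. Let these routes form $\mathcal R_j$.

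A linkage from $\mathcal R_i$ and one from $\mathcal R_j$ have the clock $(\varphi_i-\varphi_j,\varphi_i)$. If the asserted bound fails, then Theorem 4.1 gives a path of well-linked sets in $G[P]$, of width $5\Delta w$ and length $\ell$, that is entered along a linkage of routes.

Let $|Y|<w$. At least $3\Delta w$ last outputs continue along their routes, avoiding $Y$, through distinct ports to vertices outside $P\cup Y$. Let $S$ be the set reachable from these vertices in $G-P-Y$. Then at most $\partial(P)/2-3\Delta w+\Delta w$ arcs leave $P\cup S$, and so $\partial(P\cup S)<\partial(P)$.

By Lemma 5.1(1), the set $P\cup S$ is not small, and so its complement is. Thus $S$ contains all but $2\rho$ vertices of $T$. The same holds for the set defined symmetrically from the first inputs. These two sets meet, and Lemma 3.6 gives a cycle of well-linked sets, contrary to our assumption. ∎

For $U$, a return walk may have to pass through $U$ again. We therefore reserve such walks in advance.

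**Lemma 6.2.** *If $U\ne\emptyset$, then there is a set of routes through $U$ that uses each port exactly once, and in which $\tilde O(w\ell^2N)$ pairs of good routes meet.*

*Proof.* Give value $1$ to every arc with an end in $U$, and cancel cycles inside $U$. By Lemma 3.5, we obtain $\Delta$ linkages of routes with an acyclic union. A topological order, together with $\Phi=0$, is a clock for any two of them.

*Pieces.* Let $d=\tilde O(w\ell^2)$ be a sufficiently large polylogarithmic multiple of $w\ell^2$. Partition the paths of the good routes into as few subpaths as possible, called *pieces*, such that each piece meets at most $d$ others. Single vertices form such a partition. Let $p$ be the number of pieces.

If $p\le n$, we are done. Otherwise, there are at least $p/4$ disjoint pairs of consecutive pieces, since there are only $n/2$ routes. Each such pair meets more than $d$ pieces, as we could merge it otherwise. Hence at least $pd/8$ pairs of pieces meet.

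*Reserved walks.* Add to $G[Z]$ one arc for each route, and place a terminal at the end in $Z$ of each port. This digraph is Eulerian, and $Z$ is $(1/5)$-cohesive. So any bisection of the terminals can be matched by paths that use each arc at most ten times. Lemma 3.4 gives a family $\mathcal K$ of $\tilde O(N)$ walks in $G$, with each vertex and each route in $\tilde O(1)$ of them. Proposition 3.3 gives a random concatenation of these walks, between independent uniform ports, that uses each member of $\mathcal K$ with probability $\tilde O(1/N)$.

This concatenation uses a bad route with probability $\tilde O(N/M)$, which is at most $\rho^2/(32n^2)$ by the choice of $C_1$. Take $s=\tilde O(w)$ independent samples, where $s$ is a sufficiently large polylogarithmic multiple of $w$. With positive probability, all of the following hold.

- (a) Each member of $\mathcal K$ is used by $O(\lambda)$ samples. Hence each vertex lies on $\tilde O(1)$ samples.
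- (b) For all $O\in\mathcal O$ and $I\in\mathcal I$, at least $s\rho^2/(64n^2)$ samples lead from $O$ to $I$ and use only good routes.
- (c) In at least half of the meeting pairs of pieces, both pieces *survive*, that is, they miss all good routes used by the samples.

Items (a) and (b) hold with probability tending to $1$, by the Chernoff bound and the union bound. For (c), note that a piece meets at most $d+1$ good routes. It thus fails to survive with probability $\tilde O(sd/N)$, which is at most $1/10$ by the choice of $C_2$. Markov's inequality gives (c) with probability at least $3/5$.

*A cycle of well-linked sets.* For some two of the $\Delta$ linkages, $E\ge pd/(16\Delta^2)$ pairs of their surviving pieces meet. If $E>2N^3$, choose a common vertex for each pair. Cut the topological order into intervals with between $N^3$ and $2N^3$ of these vertices each. Each cut splits at most $n$ pieces.

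In either case, we find two families of at most $2N^3$ subpaths in total, with at least $d/(32\Delta^2)$ meeting pairs per subpath. Theorem 4.1 gives a path of well-linked sets of width $5\Delta w$ and length $\ell$. It lies in the surviving pieces and is entered along good routes.

Let $|Y|<w$. At least $4\Delta w$ last outputs continue along their routes, avoiding $Y$ in $U$, to good ports entering $Z$. By Lemma 5.3, they reach all of some $O\in\mathcal O$ in $G[Z]-Y$. Symmetrically, all ports of some $I\in\mathcal I$ reach first inputs. By (a) and (b), some sample from $O$ to $I$ uses only good routes and avoids $Y$. It also misses the surviving pieces. Lemma 3.6 gives a cycle of well-linked sets, contrary to our assumption. ∎

## 7 Stage 1: a subdivision or a cycle of well-linked sets

*Proof of Theorem 1.2.* We choose routes through all regions. They are the arcs of an auxiliary digraph $A$, whose vertices are the ports of the regions.

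**Part 1: representing signed flows.** Let $a=\lceil6/\alpha\rceil^2$. For each part, we will request at most $h$ flows with values in $[-a,a]$, and we pad the list with zero flows to length $h$. For each requested flow $g$, the functions $a+g$ and $a-g$ are non-negative flows, because $G$ is Eulerian. To *fix* a part means to apply Lemma 6.1 to these $2h$ flows. In $U$, we take $2ha$ copies of the routes of Lemma 6.2. Then every vertex of $A$ has in-degree and out-degree $2ha$.

Send $1/2$ forward along each route for $a+g$, and $1/2$ backward along each route for $a-g$. This reproduces the value of $g$ at every port, however the routes pair the ports.

Now suppose that a flow in a union of parts carries one unit from each port of a set $I$ and one unit to each port of a set $I'$. Suppose that we request its restrictions to these parts. By integrality, the routes for this request then contain edge-disjoint undirected paths of $A$ that match $I$ to $I'$.

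Such a flow, with values in $[-a,a]$, exists between any two equally large sets of ports of a hub. To see this, apply the Max-Flow Min-Cut Theorem first in $G^\circ$ and then inside each part, using cohesiveness both times. Likewise, edge-disjoint paths of $G^\circ$ give such a flow in the parts through which they pass.

**Part 2: the game.** Let $n_0$ be the largest even integer at most $\rho/(6h^2)$. Call two hubs adjacent if $n_0$ edge-disjoint paths of $G^\circ$ join them and have no inner vertex in a hub. By Lemma 5.2 and Menger's Theorem, every bipartition of the hubs has an adjacent pair across it. Take a spanning tree, and number the hubs $H_1,\dots,H_h$ so that parents precede their children.

For $j>1$, let $O_j$ and $I_j$ be the sets of first and last edges of the $n_0$ paths from the parent of $H_j$ to $H_j$. Put $I_1=O_2$. For each $j>1$, request the flow from $O_j$ to $I_j$ along these paths. In the parent $H_i$ of $H_j$, request a flow from $I_i$ to $O_j$. Then fix all parts outside the hubs.

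We play the cut-matching game on $I_1$. Before round $j$, the parts of $H_1,\dots,H_{j-1}$ have been fixed. Their routes and those outside the hubs give edge-disjoint undirected walks that match $I_1$ to $I_j$. Transfer the bisection of the cut player to $I_j$ along these walks. Request a flow in $H_j$ from one half to the other, and fix the parts of $H_j$. The resulting paths give a matching across the bisection, which we transfer back to $I_1$.

Each round uses each route at most once. By Proposition 3.2, and since $A$ is Eulerian, at least $\min(|S\cap I_1|,|I_1\setminus S|)/(4h)$ arcs leave every set $S\subseteq V(A)$. Proposition 3.3 gives a random path of $A$, with independent uniform ends in $I_1$, that uses each route with probability $\tilde O(1/N)$.

**Part 3: the subdivision.** Regard this path as a walk in $G$ from the head of its first port to the head of its last port. We charge its last vertex to a fixed route that starts with this last port. That route passes through a part, and the bound $\tilde O(1/N)$ still holds.

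By Lemmas 5.1, 6.1, and 6.2, only $\tilde O(w\ell^2M)$ pairs of good routes meet, including the pairs of equal routes. Hence two independent walks meet on good routes with probability
$$p=\tilde O(w\ell^2M/N^2)\le1/(16000t),$$
by the choice of $C_2$. A walk uses a bad route with probability $\tilde O(N/M)\le1/100$.

Keep those ports of $I_1$ for which this last probability is at most $1/10$, both conditioned on starting there and conditioned on ending there. At least $0.8n_0$ ports are kept. Choose two kept ports independently and uniformly. Join them by two successive walks through a uniform port of $I_1$, conditioned on using no bad route. The condition has probability at least $0.8$.

The resulting distribution is at most $0.8^{-3}<2$ times the distribution of two unconditioned successive walks. Two independent copies therefore meet with probability at most $16p$, and Lemma 3.7 completes the proof. ∎

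## 8 Stage 2: a grid in a cycle of well-linked sets

Let $k$ be large, and consider a cycle of well-linked sets of width $w=100k^2$. Choose a linkage from all inputs to all outputs in each cluster. With the joining paths, these linkages form $w$ disjoint *tracks* through $S_1,\dots,S_\ell$.

A run of clusters *realizes* a bijection between two sets of tracks if it contains disjoint paths that join the corresponding first inputs and last outputs accordingly. We think of these paths as traced by *tokens*. Identities are always realized, and realized bijections can be restricted and composed along the cycle. Every cluster realizes some bijection between any two sets of equal size.

A *hop* is a path in a cluster from one track to another, with no inner vertex on a track. Every input reaches every output, so the hops of each cluster form a strongly connected digraph on the tracks.

A path *crosses* some tokens if it meets the path of each of them in one subpath and meets no other token. Suppose that a path ends on a token, and a path in later clusters starts on that token. Then we can join the two along it.

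Our goal is to route tokens $1,\dots,k$ on disjoint cycles, together with $2k$ successive disjoint paths that cross them alternately in the orders $1,\dots,k$ and $k,\dots,1$. Contracting the common subpaths, and suppressing vertices of degree two, then gives $G_k$ as a butterfly minor.

### 8.1 Buffers and mixers

Divide the clusters into runs of eight. The first cluster of a run is its *spacer*, and the other seven form a *block*. For a block, let $\Gamma$ be the connected undirected graph on the tracks whose edges are given by the hops of the block. A path of $\Gamma$ is *bare* if all its vertices have degree two in $\Gamma$. Put $p=2k+4$.

Suppose that $\Gamma$ has a bare path with $25k^2$ vertices. Choose on it two intervals of $12k^2$ tracks, with at least $4k$ tracks between them and at least $p$ beyond each. In each cluster, link $4k$ tracks between the intervals to tracks off the bare path. At least $2k$ of these paths traverse the same interval outward. Four of the seven clusters agree on this interval. We call them *active*, and we call the interval the *zone*.

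Order the zone in the direction of traversal. A path is *confined* if it meets no track outside the zone. Each active cluster has $2k$ disjoint confined paths from the first track of the zone to the last. For tracks $x<y$ of the zone, each of them has a subpath from $x$ to $y$ whose inner vertices meet only tracks strictly between $x$ and $y$.

It follows that an active cluster has a confined linkage from any $2k$ tracks of the zone onto any $2k$ later tracks. Indeed, fewer than $2k$ vertices miss one of the starting tracks, one of the target tracks, and one of the traversing paths, so Menger's Theorem applies.

The block is a *buffer* if it has a zone, and no active cluster has two disjoint confined paths from inputs to outputs that reverse their order. Every other block is a *mixer*.

**Lemma 8.1.** *If there are at least $2k(k-1)$ buffers, then $G_k$ is a butterfly minor.*

*Proof.* In a buffer, the first active cluster moves $2k$ tokens from any positions in the first third of the zone to any positions in the middle third. The fourth moves them on to any positions in the last third. Both moves preserve the order.

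In between, we can connect any two consecutive tokens in either direction. Place them on tracks $x$ and $x+1$, with $x+2$ free. A hop from $x$ to $x+1$ connects the first token to the second. For the other direction, the second token hops to $x+2$ in the second active cluster, and the first token hops to $x+1$ in the third. The vacated segment of track $x+1$ is the connection.

Use $2k(k-1)$ buffers. Through tracks and spacers, link the last third of each zone onto the first third of the next one, cyclically. Each of these linkages has $4k^2$ paths. By the Erdős–Szekeres Theorem, $2k$ of them preserve or reverse the order, and we route $2k$ tokens along these.

After a full turn, the order of the tokens is preserved or reversed. In both cases, tokens $1,\dots,k$ lie on distinct cycles. Each buffer supplies the next of the $2k(k-1)$ connections that we need. ∎

A *move* of a block is a bijection that it realizes, or the inverse of such a bijection.

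**Lemma 8.2.** *In a mixer, every transposition of every set of $k+1$ tracks is a composition of $O(k)$ moves.*

*Proof.* By conjugating with one move, it suffices to treat one set of $k+1$ tracks of our choice. A token can traverse an edge of $\Gamma$ to a free track in one move.

Consider tokens on pairwise non-adjacent vertices of an induced path of $\Gamma$. Two hops of one cluster along disjoint edges of this path are disjoint. Otherwise, exchanging their final portions would give a chord. Hence all these tokens can advance one position in a common direction with $14$ moves, one for each cluster and each direction of the hops.

*Case 1: the block has a zone.* Some active cluster then exchanges two tokens inside the zone. Keep the tokens in a row, on every second track on the two sides of the zone. One move takes a token between any two tracks of the zone, provided that it passes no other token. Thus $O(1)$ moves advance the row by one token across the zone, and $O(1)$ moves exchange the two tokens next to the zone. A transposition is a product of $O(k)$ exchanges of neighbours at successive places of the row, so $O(k)$ moves suffice.

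*Case 2: $\Gamma$ has an induced path $y_{-p},\dots,y_p$, and $y_0$ has a neighbour $z$ off this path.* Keep the tokens in a row at consecutive even positions. The tokens at $y_0$ and $y_{-2}$ can be exchanged with $O(1)$ moves, using $z$ and $y_1$. We conclude as in Case 1.

*Case 3: $\Gamma$ contains a tree of radius at most $3p$ with at least $k+2$ leaves.* Place the tokens on leaves. Any two of them can be exchanged through a spare leaf with $O(k)$ moves.

It remains to show that one of these cases occurs. Suppose not, and take a breadth-first search tree of $\Gamma$. Each of its subtrees of height at most $3p$ has at most $(3p+1)(k+1)$ vertices. Call a vertex *inner* if it has depth at least $p$ and a descendant $p$ levels below it. Inner vertices have degree two in $\Gamma$, since Case 2 fails.

Suppose that three vertices of depth $p$ have descendants of depth $3p$. Each of them starts a descending path of $p+1$ inner vertices. Consider the subgraph induced by two of these paths and by the vertices of depth less than $p$. A shortest path in it between the two lower ends is induced in $\Gamma$ and contains both paths. Because of the third path, one of its vertices of depth less than $p$ has a neighbour off it. This gives Case 2.

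So there are at most two such vertices. Below each of them, the inner vertices form a bare path, followed by a subtree of height at most $p$. All other vertices have depth less than $3p$. Hence $w\le50k^2+3(3p+1)(k+1)<100k^2$, a contradiction. ∎

### 8.2 Realizing all permutations

**Lemma 8.3.** *For a suitable constant $c$, every run that contains $c\,k^2\log^2k$ mixers and their spacers realizes all bijections between sets of $k$ tracks.*

*Proof.* Fix the starting tracks of $k$ labelled tokens. Let $a_j$ be the largest number of configurations on one set of tracks that can be reached at the end of the $j$-th mixer, with $a_0=1$.

Let $F$ be the set of configurations that can be reached just before the next mixer, and let $F(X)$ consist of those on the set $X$. The spacer carries the best set to every other set, so
$$a_j\le|F(X)|\le a_{j+1}\qquad\text{for all }X.$$
Put $\epsilon=a_{j+1}/a_j-1$.

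If the mixer realizes $\beta\colon X\to Y$, then all configurations in $\beta F(X)\cup F(Y)$ can be reached after it. So the symmetric difference of these two sets has size at most $2\epsilon a_j$. The same bound holds for the inverse of $\beta$, and the bounds add up under composition.

Let $x\in X$ and $v\notin X$. Apply Lemma 8.2 to the transposition of $x$ and $v$ in $X\cup\{v\}$, and omit the token on $v$. We conclude that all but an $O(k\epsilon)$ fraction of the configurations of $F(X)$ stay in $F$ when the token on $x$ is moved to $v$.

Let $\xi=(\xi_1,\dots,\xi_k)$ be uniform in $F$. Let $N_i$ be the number of members of $F$ that agree with $\xi$ outside coordinate $i$. Then $1\le N_i\le w-k+1$, and
$$\mathbb E\sum_i(w-k+1-N_i)=O(k^2\epsilon)(w-k).$$
By the chain rule for the entropy $H$ and the concavity of the logarithm,
$$\ln\frac{a_{j+1}w^k}{k!}\ \ge\ H(\xi)\ \ge\ \sum_iH\bigl(\xi_i\mid(\xi_{i'})_{i'\ne i}\bigr)\ =\ \mathbb E\sum_i\ln N_i\ \ge\ \bigl(k-O(k^2\epsilon)\bigr)\ln(w-k+1).$$

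Put $\delta_j=\ln(k!/a_j)\le k\ln k$. As $w=100k^2$, the last display gives $\delta_{j+1}\le1/10+O(\epsilon k^2\ln k)$. So, as long as $\delta_{j+1}\ge\ln2$,
$$\delta_j-\delta_{j+1}=\ln(1+\epsilon)=\Omega\bigl(\delta_{j+1}/(k^2\ln k)\bigr).$$
After $O(k^2\log^2k)$ mixers, more than half of all bijections onto some set $X_1$ are therefore realized.

Repeat the argument from $X_1$, and use one more cluster to reach a prescribed target set. We obtain two families of more than $k!/2$ bijections each. By the pigeonhole principle, every bijection onto the target set is a composition of a member of the first family and a member of the second. ∎

### 8.3 Crossing many tokens

**Lemma 8.4.** *Let $\sigma=\lceil k^{2/3}\rceil$. In any $64\sigma^3$ consecutive clusters, $k$ tokens can be routed between some two sets of tracks so that a path crosses $\sigma$ of them.*

*Proof.* Let $R=16\sigma^2$, fix a track $z$, and divide the clusters into $2\sigma$ runs of $2R$.

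In the second half of each run, grow a tree of tracks from $z$. In each cluster, add one hop from the tree to a new track. This gives paths from $z$ to $R$ other tracks, each of which visits distinct tracks and hops at most once per cluster. Symmetrically, the first half of the run has such paths from $R$ other tracks to $z$.

If one of these paths uses at least $\sigma$ tracks, then take a subpath that uses exactly $\sigma$. Let the tokens follow these tracks and $k-\sigma$ others, and we are done.

Otherwise, in run $j$, choose one of the $R$ paths to $z$ and one of the $R$ paths from $z$, independently and uniformly. Let $x_j$ and $y_j$ be their outer tracks. Token $j$ follows $x_j$ up to its run, passes along the two paths through $z$, and then follows $y_j$. It uses at most $2\sigma$ tracks.

The probability that another token uses $x_j$ or $y_j$ is at most $8\sigma^2/R=1/2$. So, for some choice, this does not happen for $\sigma$ of the tokens. Keep only these. Their paths are disjoint, and the track $z$ crosses them. Let $k-\sigma$ further tokens follow unused tracks. ∎

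*Proof of Theorem 1.3.* By Lemma 8.1, we may assume that all but $2k^2$ blocks are mixers.

We build each of the $2k$ crossing paths from $O(k/\sigma)$ paths given by Lemma 8.4, shortening the last one if necessary. Before each application, we use Lemma 8.3 to bring the required tokens into the required order. The first token to be crossed is the one on which the previous path ended. A last application of Lemma 8.3 brings every token to the joining path that returns it to its starting track.

There are $O(k^2/\sigma)=O(k^{4/3})$ rounds. Each takes $O(k^2\log^2k)$ mixers and $O(\sigma^3)=O(k^2)$ further clusters. Hence $O(k^{10/3}\log^2k)$ clusters suffice. ∎

## 9 Proof of the main theorem

*Proof of Theorem 1.1.* We may assume that $k$ is large, since $G_k$ is a butterfly minor of every larger cylindrical grid. Split every vertex of $G_k$ into an arc whose tail receives the entering arcs and whose head emits the leaving arcs. This gives a subcubic digraph with $4k^2$ vertices, and each of its subdivisions has $G_k$ as a butterfly minor.

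Apply Theorem 1.2 with $t=4k^2$, $w=100k^2$, and the length $\ell=O(k^{10/3}\log^2k)$ of Theorem 1.3. Both outcomes give $G_k$ as a butterfly minor. Up to logarithmic factors, the required directed treewidth is
$$k^2\cdot k^2\cdot k^{20/3}=k^{32/3}.\qquad∎$$
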